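\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[breaklinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bPsi}{\boldsymbol\Psi}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Li}{\operatorname{Li}_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Relations among generalized Rogers-Ramanujan functions]{The algebraic relations among generalized Rogers-Ramanujan functions}
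\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all polynomial relations among the series $\sum_{n\ge0}\zeta^nq^{An^2/2+Bn}/(q;q)_n$ and their derivatives in $q$. Here $A>0$ and $B$ are rational, $\zeta$ is a root of unity, and $q$ may be replaced in each series by any positive rational power of itself. The coefficients of a relation may involve modular forms, mock theta functions and infinite products. Apart from the evaluations of Euler, Rogers and Ramanujan, every relation follows from four elementary identities, one of which extends an entry on page 26 of the Lost Notebook. In particular, for $s>2$ the Rogers-Ramanujan dissection of Dixit and Kumar is the only relation among the $2s$ series that occur in it, and Rogers' identities have no analogue for these series. The proof factors the Stokes matrices at $q=1$ into elementary matrices and shows that these generate a product of special linear groups.
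\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

On pages 26 and 27 of the Lost Notebook, Ramanujan recorded two identities which connect a theta function with Rogers-Ramanujan series containing a free parameter. Both were proved by Andrews \cite{yesto}; see also \cite[Section 7.2]{aar2}. Dixit and Kumar \cite{dk} showed that the identity on page 27 is the case $s=2$ of an infinite family. With their parameter $b$ equal to $1$, their theorem says that for $s\in\mathbb N$ and $x\neq0$,
\begin{equation}\label{dissection}
\sum_{k=0}^{s-1}g_kf_k=\frac1{(q)_\infty}\sum_{n=-\infty}^\infty x^nq^{n^2/(2s)},
\end{equation}
where
\begin{equation*}
g_k:=\sum_{m=0}^\infty\frac{x^{-sm-k}q^{(sm+k)^2/(2s)}}{(q)_m},\qquad
f_k:=\sum_{n=0}^\infty\frac{x^nq^{n^2/(2s)+nk'/s}}{(q)_n},
\end{equation*}
and $k'$ is the least non-negative residue of $-k$ modulo $s$. As usual, $(w)_n=(w;q)_n:=\prod_{j=0}^{n-1}(1-wq^j)$. They call \eqref{dissection} the \emph{Rogers-Ramanujan dissection} of the theta function.

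When $s=2$ and $x=1$, every series in \eqref{dissection} is modular up to a power of $q$. This is because of the Rogers-Ramanujan identities
\begin{equation}\label{rr}
\begin{aligned}
G(q)&:=\sum_{n=0}^\infty\frac{q^{n^2}}{(q)_n}=\frac1{(q;q^5)_\infty(q^4;q^5)_\infty},\\
H(q)&:=\sum_{n=0}^\infty\frac{q^{n^2+n}}{(q)_n}=\frac1{(q^2;q^5)_\infty(q^3;q^5)_\infty},
\end{aligned}
\end{equation}
and Rogers' identities \cite{rogers}
\begin{equation}\label{rogers}
\sum_{n=0}^\infty\frac{q^{n^2}}{(q^4;q^4)_n}=\frac{G(q)}{(-q^2;q^2)_\infty},\qquad
\sum_{n=0}^\infty\frac{q^{n^2+2n}}{(q^4;q^4)_n}=\frac{H(q)}{(-q^2;q^2)_\infty}.
\end{equation}
The dissection then becomes $G(q)G(q^4)+qH(q)H(q^4)=(-q;q^2)_\infty^2$, one of Ramanujan's forty identities.

Dixit and Kumar gave heuristic evidence that for $s>2$ their series are not modular and satisfy nothing like \eqref{rogers}. They also asked whether the identity on page 26 extends to all $s$, whether there are identities with three or more factors in each term, and whether more of the forty identities come from identities with a free parameter. These are all parts of one question: \emph{what are all the polynomial identities among such series, if modular objects are allowed as coefficients?} We answer it in this paper.

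Write $e(z):=e^{2\pi iz}$ and $q^u:=e(u\tau)$, where $\Im\tau>0$. For rational $A>0$, put
\begin{equation*}
F_A(z)=F_A(z;\tau):=\sum_{n=0}^\infty\frac{q^{An^2/2}e(nz)}{(q)_n}.
\end{equation*}
By a \emph{generalized Rogers-Ramanujan function} we mean here a function of $\tau$ of the form
\begin{equation}\label{family}
F_A(\alpha+\beta\lambda\tau;\lambda\tau)=\sum_{n=0}^\infty\frac{e(n\alpha)\,q^{\lambda(An^2/2+\beta n)}}{(q^\lambda;q^\lambda)_n}
\qquad(\alpha,\beta\in\Q,\ \lambda\in\Q_{>0}).
\end{equation}
For $\alpha=0$ and $\lambda=1$, these are the Nahm sums of rank one.

Zagier \cite[Chapter II]{zagier} proved that exactly seven Nahm sums of rank one are modular. Calegari, Garoufalidis and Zagier \cite{cgz} obtained a necessary condition for modularity in every rank, and Hakimoglu-Brown \cite{hb} has classified the modular sums of rank two. These theorems test one series at a time. They do not exclude identities among non-modular series, and \eqref{dissection} shows that such identities exist. Difference Galois theory, as in the work of Roques \cite{roques}, describes relations among functions of $z$ for fixed $q$. It does not detect evaluations such as \eqref{rr} and \eqref{rogers}, which hold only at special values of $z$. Differential transcendence in $q$ was recently proved in \cite[Theorem 3]{pattern} for a quotient of two series with $A=2$ whose argument has a pole at $q=1$. We know of no earlier result that determines the relations among the series \eqref{family}.

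We first list the identities that do hold. Let $A=r/s$ in lowest terms, with $0<r<s$, and let $r\bar r\equiv1\pmod s$. Define
\begin{gather*}
U_A(z)=U_A(z;\tau):=\left(e\Big(\frac{\bar rjk}s\Big)F_A\Big(z+\frac{j+k\tau}s\Big)\right)_{0\le k,j<s},\qquad
F_A^*(z):=F_{1-A}\Big(z+\frac{1+\tau}2\Big),\\
\vartheta_j(z):=\sum_{n=-\infty}^\infty q^{n^2/(2rs)}e\Big(-\frac{nz}r-\frac{\bar rjn}s\Big),\qquad
\Delta_A:=\det\Big(e\Big(\frac{\bar rjk}s\Big)\Big)_{0\le k,j<s}\ne0.
\end{gather*}
The rows of $U_A$ are indexed by $k$.

\begin{theorem}\label{four}
Let $A=r/s$ be as above. For all $z\in\C$,
\begin{gather}
F_A(z)-F_A(z+\tau)=q^{A/2}e(z)F_A(z+A\tau),\label{rec}\\
\det U_A(z)=\Delta_A,\label{det}\\
\frac1s\sum_{j=0}^{s-1}e\Big(\frac{\bar rj(k-l)}s\Big)F_A\Big(z+\frac{j+k\tau}s\Big)F_A^*\Big(z+\frac{j+l\tau}s\Big)=
\begin{cases}1,&s\mid k-l,\\0,&s\nmid k-l,\end{cases}\label{orth}\\
(q)_\infty F_{1/A}\Big(-\frac zA\Big)=\frac1s\sum_{j=0}^{s-1}\vartheta_j(z)F_A^*\Big(z+\frac js\Big),\label{theta}
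\end{gather}
where in \eqref{orth} we take $0\le k<s$ and $r-s\le l<r$.
\end{theorem}

These identities are elementary and of familiar types. For $A=1/2$, \eqref{theta} is Ramanujan's identity on page 26 (compare \cite{morita}), and \eqref{det} appears in \cite[Section 6]{dk}. Identity \eqref{orth} is a quadratic relation of the kind studied in \cite{gz,gw}. For $A=1/s$, \eqref{theta} is the extension of the page 26 identity that Dixit and Kumar asked for, and \eqref{det} is an identity with $s$ factors in each term. Our main result is that the list is complete.

To state it, we need a field of coefficients. Let $\cK$ be the field of functions meromorphic on $\{\Im\tau>0\}\cup\{\Re\tau>0\}$. Call a finite list $p_1,\dots,p_n$ of meromorphic functions on the upper half-plane \emph{triangular} if, for some $N\in\mathbb N$,
\begin{equation}\label{triangular}
p_a(\tau+N)=p_a(\tau),\qquad p_a\Big(\frac\tau{N\tau+1}\Big)=\sum_{b\le a}c_{ab}(\tau)p_b(\tau),\qquad c_{ab}\in\cK,\ c_{aa}\ne0.
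\end{equation}
Let $\cM$ be the field generated by the members of all triangular lists. By Lemma \ref{field} below, $\cM$ is closed under differentiation and contains
\begin{itemize}
\item all rational powers of $q$;
\item all modular and quasimodular forms of integral or half-integral weight and any level;
\item all products $(e(\alpha)q^\beta;q^\lambda)_\infty$ with $\alpha,\beta\in\Q$ and $\lambda\in\Q_{>0}$;
\item all mock modular forms with cuspidal shadow, and so Ramanujan's mock theta functions.
\end{itemize}

Call a quadruple $(A,\alpha,\beta,\lambda)$ of rational numbers \emph{admissible} if
\begin{equation*}
0<A=\frac rs\le\frac12,\qquad0\le\alpha,\beta<\frac1s,\qquad\lambda>0,\qquad(A,\alpha,\beta)\ne\big(\tfrac12,0,0\big).
\end{equation*}

\begin{theorem}\label{main}
Let $(A_i,\alpha_i,\beta_i,\lambda_i)$ be finitely many distinct admissible quadruples, let $s_i$ be the denominator of $A_i$, and put
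\begin{equation*}
U_i:=U_{A_i}(\alpha_i+\beta_i\lambda_i\tau;\lambda_i\tau).
\end{equation*}
The ideal of polynomial relations over $\cM$ among the entries of the $U_i$ and all their derivatives in $\tau$ is generated by the equations $\det U_i=\Delta_{A_i}$ and their derivatives. Thus the entries and their first $d$ derivatives generate a field of transcendence degree $(d+1)\sum_i(s_i^2-1)$ over $\cM$.
\end{theorem}

The proof occupies Sections \ref{asym} and \ref{pmr}. We now give some consequences. The first is the answer to the question above.

\begin{corollary}\label{complete}
Every polynomial identity over $\cM$ among the series \eqref{family} follows from the identities of Theorem \textup{\ref{four}}, Euler's evaluation $F_1(z)=(-q^{1/2}e(z))_\infty$, and the evaluations of the four entries of $U_{1/2}(0)$ given by \eqref{rr} and \eqref{rogers} at $\pm q$. Here $\tau$ may be replaced by any $\lambda\tau$.
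\end{corollary}

The next corollary strengthens Zagier's theorem from non-modularity to differential transcendence.

\begin{corollary}\label{single}
The series \eqref{family} lies in $\cM$ if $A=1$, if $A=2$ and $\alpha,\beta\in\Z$, or if $A=\frac12$ and $2\alpha,2\beta\in\Z$. In every other case it satisfies no algebraic differential equation over $\cM$.
\end{corollary}

For the dissection we obtain the following.

\begin{corollary}\label{only}
Let $s\ge3$ and $x=e(\alpha)q^\beta$ with $\alpha,\beta\in\Q$. Every polynomial relation over $\cM$ among $f_0,\dots,f_{s-1},g_0,\dots,g_{s-1}$ is a multiple of \eqref{dissection}. Moreover, the series
\begin{equation*}
\sum_{n=0}^\infty\frac{q^{\lambda sn^2/2}}{(q^\lambda;q^\lambda)_n},\qquad
\sum_{n=0}^\infty\frac{q^{\lambda n^2/(2s)}}{(q^\lambda;q^\lambda)_n}\qquad(s\ge3,\ \lambda\in\Q_{>0}),
\end{equation*}
taken all together and with all their derivatives, are algebraically independent over $\cM$.
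\end{corollary}

In particular, there is no relation between $\sum q^{3n^2/2}/(q)_n$ and $\sum q^{n^2}/(q^6;q^6)_n$, the pair examined in \cite[Section 7]{dk}. The evidence given there concerns the arithmetic nature of a value of the dilogarithm. Our proof needs no information of that kind.

Finally, we find all identities with a free parameter.

\begin{corollary}\label{free}
Let $w$ be a variable. Consider a polynomial identity among series $F_A(cw+\alpha+\beta\lambda\tau;\lambda\tau)$ with $c\in\Q\setminus\{0\}$. Suppose that its coefficients are holomorphic in $(w,\tau)$ and lie in $\cM$ for each rational $w$, as theta functions do. Then it follows from Theorem \textup{\ref{four}} and Euler's evaluation of $F_1$.
\end{corollary}

Each identity in Theorem \ref{four} involves a single base. Hence the identities that link two bases, such as Ramanujan's $H(q)G(q^{11})-q^2G(q)H(q^{11})=1$, cannot be deformed within this family while keeping the link.

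\section{Preliminaries}\label{prelim}

We use Euler's identities
\begin{equation}\label{euler}
\sum_{n=0}^\infty\frac{w^n}{(q)_n}=\frac1{(w)_\infty}\quad(|w|<1),\qquad
\sum_{n=0}^\infty\frac{(-w)^nq^{n(n-1)/2}}{(q)_n}=(w)_\infty.
\end{equation}
Throughout, we write
\begin{equation*}
\sigma:=1/\tau,\qquad Q^u:=e(u\sigma).
\end{equation*}
The substitution $\tau\mapsto\tau/(N\tau+1)$ is then $\sigma\mapsto\sigma+N$. Both it and $\tau\mapsto\tau+N$ map $\cK$ into itself. Note that $|Q|>1$ exactly when $\Im\tau>0$.

We need the following facts about Faddeev's quantum dilogarithm $\Gamma(u)=\Gamma(u;\tau)$; see \cite[Appendix A]{ak}, and \cite{fw} for this normalization. It is meromorphic on $\C\times(\C\setminus(-\infty,0])$, and
\begin{equation}\label{faddeev}
\Gamma(u)=\frac{(qe(u);q)_\infty}{(Q^u;Q^{-1})_\infty}\quad(\Im\tau>0),\qquad
\Gamma(u)=\frac{(Q^{u+1};Q)_\infty}{(e(u);q^{-1})_\infty}\quad(\Im\tau<0).
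\end{equation}
Its poles are the points $m\tau+n$ with integers $m,n\ge0$, and the pole at $0$ is simple. Let $\theta=\arg\tau$ and $|\theta|/2<\psi<\pi/2$. Then, locally uniformly in $\tau$ and $\psi$, as $u\to\infty$,
\begin{equation}\label{fadasym}
\Gamma(u)\to1\quad\Big(\arg u=\frac\theta2+\psi\Big),\qquad
\Gamma(u)=e\Big(-\frac{\sigma u^2}2+O(|u|)\Big)\quad\Big(\arg u=\frac\theta2-\psi\Big).
\end{equation}

\begin{lemma}\label{field}
Any finitely many products of members of triangular lists belong to one triangular list. The field $\cM$ is closed under differentiation and contains the functions listed in the introduction.
\end{lemma}

\begin{proof}
In \eqref{triangular} we may replace $N$ by any multiple. Given two triangular lists, their concatenation is therefore triangular, and so is the list of their products in lexicographic order. A triangular list followed by its derivatives is also triangular. This proves the closure properties.

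A power of $q$, or a modular form, is a triangular list by itself, and the list $1,E_2$ is triangular. Let $u=\alpha+\beta\tau$ with $(\alpha,\beta)\in\Q^2\setminus\Z^2$. By \eqref{faddeev}, $(qe(u);q)_\infty$ is the product of $\Gamma(u)\in\cK$ and a function periodic in $\sigma$, so it too is a triangular list. The non-zero products with $(\alpha,\beta)\in\Z^2$ reduce to Dedekind's eta function. The same arguments apply with $\lambda\tau$ in place of $\tau$.

Let $f$ be mock modular of weight $k$ with cuspidal shadow. For suitable $N$ there is a cusp form $g$ such that \cite{mock}
\begin{equation*}
(N\tau+1)^{-k}f\Big(\frac\tau{N\tau+1}\Big)-f(\tau)=\int_{1/N}^{1/N+i\infty}g(u)(u+\tau)^{-k}\,du.
\end{equation*}
The right side lies in $\cK$, so the list $1,f$ is triangular.
\end{proof}

A function of $\sigma$ has \emph{exponential type} in a region if it is $O(e^{C|\sigma|})$ there for some $C$.

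\begin{lemma}\label{carleman}
Let $f\not\equiv0$ be holomorphic and of exponential type in $\{\Re\sigma\ge0,\ |\sigma|\ge R_0\}$, or in the mirror image of this region. Suppose that $\log|f(iy)f(-iy)|\le cy+O(1)$ as $y\to+\infty$. Then $c\ge0$. If $f$ vanishes on an infinite real arithmetic progression with difference $N$, then $c\ge2\pi/N$.
\end{lemma}

\begin{proof}
We treat the right half-plane. Let $r_ne^{i\theta_n}$ be the zeros of $f$. Carleman's formula \cite[Section 3.7]{titchmarsh} reads
\begin{align*}
\sum_{r_n<R}\Big(\frac1{r_n}-\frac{r_n}{R^2}\Big)\cos\theta_n
&=\frac1{\pi R}\int_{-\pi/2}^{\pi/2}\log|f(Re^{i\theta})|\cos\theta\,d\theta\\
&\quad+\frac1{2\pi}\int_{R_0}^R\Big(\frac1{y^2}-\frac1{R^2}\Big)\log|f(iy)f(-iy)|\,dy+O(1).
\end{align*}
The right side is at most $\frac c{2\pi}\log R+O(1)$. The left side is non-negative, and in the second case it is at least $\frac1N\log R-O(1)$.
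\end{proof}

\section{Proof of the four identities}\label{ident}

\begin{proof}[Proof of Theorem \textup{\ref{four}}]
To get \eqref{rec}, cancel $1-q^n$ on its left side and shift the index.

For $k\in\Z$, let $R_k$ be the row $\big(e(\bar rjk/s)F_A(z+(j+k\tau)/s)\big)_{0\le j<s}$. By \eqref{rec},
\begin{equation}\label{rows}
R_k-R_{k+s}=q^{A/2+k/s}e(z)R_{k+r}.
\end{equation}
Arrange $R_k,\dots,R_{k+s-1}$ according to their indices modulo $s$. By \eqref{rows}, the determinant of this matrix does not depend on $k$. It tends to $\Delta_A$ as $k\to\infty$, which proves \eqref{det}.

By the finite $q$-binomial theorem, the coefficient of $e(nz)$ in $F_A(z+k\tau/s)F_A^*(z+l\tau/s)$ is
\begin{equation*}
q^{An^2/2+kn/s}\sum_{m=0}^n\frac{(-1)^mq^{m(m+1)/2-cm}}{(q)_m(q)_{n-m}}=q^{An^2/2+kn/s}\frac{(q^{1-c})_n}{(q)_n},\qquad c:=\frac{rn+k-l}s.
\end{equation*}
The average over $j$ in \eqref{orth} keeps exactly those $n$ for which $c$ is an integer. Since $-r<k-l<2s-r$, we have $0<c<n+1$ when $n\ge1$, and then $(q^{1-c})_n=0$. The term $n=0$ gives the right side of \eqref{orth}.

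Lastly, $(q^{n+1})_\infty=0$ for $n<0$, so \eqref{euler} gives
\begin{align*}
(q)_\infty F_{1/A}\Big(-\frac zA\Big)
&=\sum_{n=-\infty}^\infty q^{n^2/(2A)}e\Big(-\frac{nz}A\Big)\sum_{m=0}^\infty\frac{(-1)^mq^{m(m+1)/2+mn}}{(q)_m}\\
&=\sum_{m=0}^\infty\frac{(-1)^mq^{(1-A)m^2/2+m/2}e(mz)}{(q)_m}\sum_{M\equiv rm\,(\mathrm{mod}\,s)}q^{M^2/(2rs)}e\Big(-\frac{Mz}r\Big),
\end{align*}
where $M=sn+rm$. The double series converges absolutely because $A<1$. Detecting the congruence by $\frac1s\sum_je(j(m-\bar rM)/s)$ gives \eqref{theta}.
\end{proof}

\section{Asymptotic analysis}\label{asym}

In this section $0<A=r/s<1$. The series $F_A$ then converges for $|q|>1$ as well, and
\begin{equation}\label{flip}
F_A(z;\tau)=F_{1-A}\Big(z+\frac{1-\tau}2;-\tau\Big).
\end{equation}
We let $\tau$ range over both half-planes.

\subsection{The leading term}
On the boundary of a large half-disc in $\Re y\ge0$ we have $|1-y|>|y|^A$. By Rouch\'e's theorem, for real $\phi$ the equation
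\begin{equation*}
1-y=e(\phi)y^A
\end{equation*}
has exactly one root $y=y_A(\phi)$ with $\Re y>0$, and this root is simple. Using principal branches, put
\begin{equation*}
\nu(\phi)=\nu_A(\phi):=\frac1{4\pi^2}\Big(\Li(1-y)+\frac A2\log^2y\Big).
\end{equation*}
This function has period $1$, and
\begin{equation}\label{nu}
\nu'(\phi)=\frac{\log y}{2\pi i},\qquad\nu(-\phi)=\overline{\nu(\phi)},\qquad\nu_{1-A}\big(\phi+\tfrac12\big)=-\nu_A(\phi).
\end{equation}
The last formula comes from $y_{1-A}(\phi+\frac12)=1/y_A(\phi)$ and Landen's identity $\Li(1-y)+\Li(1-1/y)=-\frac12\log^2y$.

For $\phi=0$ and $q\to1^-$, the next result is Ramanujan's asymptotic formula; see \cite{mcintosh}.

\begin{theorem}\label{leading}
Let $\phi$ and $B$ be real. As $\Im\sigma\to\pm\infty$, uniformly for bounded $\Re\sigma$,
\begin{equation*}
Q^{-\nu(\phi)}F_A(\phi+B\tau;\tau)\longrightarrow\frac{y^B}{\sqrt{A+(1-A)y}}.
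\end{equation*}
\end{theorem}

\begin{proof}
The right side is unchanged by $(A,B,y)\mapsto(1-A,\frac12-B,1/y)$. By \eqref{flip} and \eqref{nu}, we may therefore assume that $\Im\tau>0$. Put $h=-2\pi i\tau$, so that $q=e^{-h}$ and $Q=e^{4\pi^2/h}$. Both $h$ and $\arg h$ tend to $0$. Termwise integration with the first identity in \eqref{euler} gives
\begin{equation*}
F_A(\phi+B\tau)=\frac1{i\sqrt{2\pi Ah}}\int_{-1-i\infty}^{-1+i\infty}\exp\Big(\frac{(u-2\pi i\phi+Bh)^2}{2Ah}\Big)\frac{du}{(e^u)_\infty}.
\end{equation*}

Consider the curve $u(t)=2\pi it+A\log y(t)$, where $t$ is real. On it,
\begin{equation*}
e^u=1-y,\qquad u'(t)=\frac{2\pi i}\delta,\qquad\delta:=1-A+\frac Ay,\qquad\Re\delta>0.
\end{equation*}
So $\Im u$ increases with $t$. Also $u(t+1)=u(t)+2\pi i$ and $u(0)<0$. When $\arg h$ is small, all the poles $nh+2\pi ik$ with $n\ge0$ thus lie to the right of the curve, and we may move the contour onto it.

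Since $e^u$ stays in a compact subset of $\{\Re w<1\}$, the Euler-Maclaurin formula gives $1/(e^u)_\infty=y^{-1/2}\exp(\Li(e^u)/h+O(h))$ uniformly in $t$. The integrand is then
\begin{equation*}
y^{-1/2}e^{B(u-2\pi i\phi)/A}e^{g(t)/h}(1+O(h)),\qquad g(t):=\Li(e^u)+\frac{(u-2\pi i\phi)^2}{2A},
\end{equation*}
and its first two factors are bounded. We find that
\begin{equation*}
g(\phi)=4\pi^2\nu(\phi),\qquad g'(t)=-\frac{4\pi^2(t-\phi)}{A\delta(t)}.
\end{equation*}
As $\delta$ is periodic, there are $c,C>0$ with $\Re(g(t)-g(\phi))\le-c(t-\phi)^2$ and $|g(t)-g(\phi)|\le C(t-\phi)^2$ for all $t$. Laplace's method now gives the limit $y^{B-1/2}\delta^{-1/2}$ evaluated at $t=\phi$, as required.
\end{proof}

The exponentially small corrections to Theorem \ref{leading} are governed by the function
\begin{equation*}
\Omega(m):=m+\nu\big(m+\tfrac A2\big)-\nu\big(m-\tfrac A2\big)\qquad(m\in\mathbb R).
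\end{equation*}

\begin{lemma}\label{omega}
\textup{(i)} We have $\Omega(m+1)=\Omega(m)+1$ and $\Omega(-m)=-\overline{\Omega(m)}$, and $\Re\Omega$ is strictly increasing.

\textup{(ii)} If $A<\frac12$ and $|m|\le A/2$, then $\Im\Omega(m)>0$.

\textup{(iii)} If $A=\frac12$, then $\Omega(m)$ is real exactly when $m\in\frac14+\frac12\Z$. On $(-\frac14,\frac14)$ we have $\Im\Omega>0$, and $\Re\Omega/\Im\Omega$ is strictly increasing.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{nu}, since $|\Re\nu'|=|\arg y|/(2\pi)<\frac14$.

The function $\Im\nu$ is odd and vanishes at $0$ and $\frac12$. Its derivative $-\log|y|/(2\pi)$ is positive at $0$. The derivative vanishes only when $|y|=|1-y|=1$, and so at most twice in a period. Hence $\Im\nu$ is positive on $(0,\frac12)$ and has one critical point there. Now
\begin{equation*}
\Im\Omega(m)=\Im\nu\big(\tfrac A2+m\big)+\Im\nu\big(\tfrac A2-m\big),
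\end{equation*}
which gives (ii). For $A=\frac12$, \eqref{nu} gives $\Im\Omega(m)=2\Im\nu(m+\frac14)$. This even function vanishes exactly on $\frac14+\frac12\Z$, and it is positive and decreasing on $[0,\frac14)$. With (i), this proves (iii).
\end{proof}

\subsection{Continuation across the real axis}
For non-real $\tau$, define
\begin{equation}\label{Wdef}
\cW^\pm(z;\tau):=\sum_{n=0}^\infty F_A(z\pm An;\tau)\frac{Q^{An^2/2\pm nz}}{(Q;Q)_n}.
\end{equation}
We continue these functions by writing them as state integrals, following Garoufalidis and Kashaev \cite{gk}; see also \cite{gw,fw}.

\begin{theorem}\label{continuation}
Let $z=\phi+B\tau$ with $\phi$ and $B$ real. Then $\cW^+$ extends holomorphically to $\C\setminus(-\infty,0]$, and $\cW^-$ to $\C\setminus[0,\infty)$. The function $\cW^\pm$ has exponential type in the region $|\arg(\pm\sigma)|\le3\pi/4$, $|\sigma|\ge1$.
\end{theorem}

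\begin{proof}
Since $\cW^-(z;\tau)=\overline{\cW^+(-\bar z;-\bar\tau)}$, it suffices to treat $\cW^+$. Integrate
\begin{equation*}
I(u):=\Gamma(u)Q^{Au^2/2+zu}
\end{equation*}
along the two rays that leave $-(1+\tau)/2$ in the directions $\theta/2\pm\psi$. By \eqref{fadasym} and $0<A<1$, the integrand has Gaussian decay on both rays. So the integral is holomorphic for $\tau\in\C\setminus(-\infty,0]$.

Let $\Im\tau>0$. Write $u=u_0+m\tau+n$ with $m,n\in\Z$ and $u_0$ in a compact set that avoids $\Z\tau+\Z$, and put $M=m|\tau|$. By \eqref{faddeev},
\begin{equation*}
\log|I(u)|\le\tfrac12\log|Q|\,\big(An^2-\max(n,0)^2-AM^2+\min(M,0)^2\big)+O(1+|m|+|n|).
\end{equation*}
For large $u$ between the rays, $M+n\ge c(|M|+|n|)$ with a fixed $c>0$. The expression in brackets equals $-AM^2-(1-A)n^2$ if $M,n\ge0$, equals $A(n^2-M^2)$ if $n<0$, and equals $(1-A)(M^2-n^2)$ if $M<0$. So $I$ has Gaussian decay between the rays, away from the lattice. For $\Im\tau<0$ the same estimate holds with $M$ and $n$ interchanged and $|Q|$ inverted.

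For non-real $\tau$, we may therefore evaluate the integral by residues. By \eqref{faddeev}, the residue of $I$ at $m\tau+n$ is
\begin{equation*}
\operatorname*{Res}_{u=0}\Gamma(u)\cdot\frac{q^{Am^2/2}e(m(z+An))}{(q)_m}\cdot\frac{Q^{An^2/2+nz}}{(Q;Q)_n}.
\end{equation*}
The residues add up to $\cW^+$ times the first factor, which is holomorphic and non-zero on the cut plane. This gives the continuation.

If $|p|=e^{\pm t}$ with $t>0$, then $\sum_n|p|^{An^2/2+cn}/|(p;p)_n|\le\exp(C(t+1/t))$ for fixed real $c$. Applying this to $p=q$ and $p=Q$, we get
\begin{equation*}
\log|\cW^+|\le C|\sigma|^2/|\Im\sigma|\qquad(|\sigma|\ge1).
\end{equation*}
This is enough outside any sector about the positive axis. Now take the square with diagonal $[R,3R]$. On its sides,
\begin{equation*}
\Re\Big(\frac1{\sigma-R}+\frac1{3R-\sigma}\Big)\ge\frac1{2|\Im\sigma|}.
\end{equation*}
So $\cW^+\exp\big(-18CR^2(\frac1{\sigma-R}+\frac1{3R-\sigma})\big)$ is bounded in the square, and has modulus at most $1$ on the boundary apart from the two real vertices. By the maximum principle, $\log|\cW^+|\le C'R$ for $|\sigma-2R|\le R/2$. These discs cover the remaining sector outside a compact set.
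\end{proof}

\subsection{Factorization into elementary matrices}\label{factor}
Fix rational $\alpha$ and $\beta$, and let $U:=\Delta_A^{-1/s}U_A(\alpha+\beta\tau)$. Then $\det U=1$ in both half-planes; for $|q|>1$, let $k\to-\infty$ in the proof of \eqref{det}. For $j\in\Z$, put
\begin{equation*}
\phi_j:=\alpha+\frac js,\qquad m_j:=\phi_j+\frac A2,\qquad X_j:=e(\beta)E_{j+r,j},\qquad Y_j:=e(-\beta)E_{j,j+r},
\end{equation*}
where the $E_{k,j}$ are the matrix units, with indices taken modulo $s$.

Let $w_j^\pm$ be the column with entries
\begin{equation*}
\Delta_A^{-1/s}e(\bar rjk/s)\,\cW^\pm\big(\phi_j+(\beta+k/s)\tau\big)\qquad(0\le k<s).
\end{equation*}
From \eqref{Wdef} we have $\cW^\pm(z)-\cW^\pm(z\pm1)=Q^{A/2\pm z}\cW^\pm(z\pm A)$, and hence
\begin{equation*}
w_j^\pm-w_{j\pm s}^\pm=e(\pm\beta)Q^{A/2\pm\phi_j}w_{j\pm r}^\pm.
\end{equation*}
Let $W_j^+$ have the columns $w_j^+,\dots,w_{j+s-1}^+$, and let $W_j^-$ have the columns $w_{j+r-s}^-,\dots,w_{j+r-1}^-$. Each column is placed according to its index modulo $s$. Then
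\begin{equation}\label{Wstep}
W_{j+1}^+=W_j^+(1-Q^{m_j}X_j),\qquad W_{j+1}^-=W_j^-(1+Q^{-m_j}Y_j).
\end{equation}
Only the term $n=0$ of \eqref{Wdef} survives as $Q^{\pm\phi_j}\to0$. Thus
\begin{equation}\label{Wlimit}
U=W^+_{-\infty}=W^-_{+\infty}\quad(|Q|>1),\qquad U=W^+_{+\infty}=W^-_{-\infty}\quad(|Q|<1).
\end{equation}
So $U^{-1}W_j^\pm$ is a convergent infinite product of elementary matrices. It has determinant $1$ and is periodic in $\sigma$.

Finally, let $V:=\operatorname{diag}(\nu(\phi_0),\dots,\nu(\phi_{s-1}))$, $Z:=UQ^{-V}$ and $\Psi_j^\pm:=W_j^\pm Q^{-V}$. Then \eqref{Wstep} becomes
\begin{equation}\label{Pstep}
\Psi_{j+1}^+=\Psi_j^+(1-Q^{\Omega(m_j)}X_j),\qquad\Psi_{j+1}^-=\Psi_j^-(1+Q^{-\Omega(m_j)}Y_j).
\end{equation}
By Theorem \ref{leading}, $Z$ tends to the same constant matrix $Z_0$ as $\Im\sigma\to+\infty$ and as $\Im\sigma\to-\infty$. Up to non-zero column factors, $Z_0$ is the Vandermonde matrix of the numbers $e(\bar rj/s)y(\phi_j)^{1/s}$. These are distinct, because $y(\phi)$ determines $e(\phi)$. So $\det Z=Q^{-\operatorname{tr}V}$ has a non-zero limit, which forces $\operatorname{tr}V=0$. Hence $Z$ and the $\Psi_j^\pm$ also have determinant $1$.

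\section{Proof of the main result}\label{pmr}

Quotients of the matrices $\Psi_j^\pm$ play the role of Stokes matrices. Such quotients were studied for knot invariants by Garoufalidis, Gu and Mari\~no \cite{ggm} and by Fantini and Wheeler \cite{fw}. We show that they generate as large a group as possible (Theorem \ref{dense}), and that they preserve every space of relations (Theorem \ref{rigid}). The model for this argument is Ramis' density theorem for linear differential equations \cite[Chapter 8]{vdps}. The reduction to pairs of factors is the Goursat-Kolchin-Ribet argument \cite[Section 1.8]{katz}.

Fix the quadruples of Theorem \ref{main} and an integer $d\ge0$. Let
\begin{equation*}
\Lambda:=\C[\eps]/(\eps^{d+1}),\qquad\cG:=\prod_i\SL_{s_i}(\Lambda).
\end{equation*}
This is a connected complex algebraic group with perfect Lie algebra. Apply Section \ref{factor} to each quadruple, with $\lambda_i\tau$ in place of $\tau$. From now on, $U$, $Z$ and $W:=W_0^+$ denote the resulting tuples of matrices. Boldface denotes the truncated Taylor series in $\sigma$; for example, $\mathbf U(\sigma):=U(\sigma+\eps)\in\cG$. By Cauchy's estimates, $\mathbf Z\to Z_0$ at both ends of the imaginary axis.

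The \emph{exponents} of the $i$-th factor are the numbers $\omega_{ij}:=\Omega(m_j)/\lambda_i$ for $j\in\Z$. Their real parts increase strictly with $j$. For $\omega\in\C$, define $X(\omega)$ and $Y(\omega)$ in $\operatorname{Lie}\cG$ as follows. If $\omega=\omega_{ij}$, their $i$-th components are $e(\omega\eps)X_j$ and $e(-\omega\eps)Y_j$ respectively. If $\omega$ is not an exponent of the $i$-th factor, both components are $0$.

For real $t$, let $\bPsi^\pm_{\ge t}$ have $i$-th component $\bPsi_j^\pm$, where $j$ is least with $\Re\omega_{ij}\ge t$. Define $\bPsi^\pm_{>t}$ in the same way with strict inequality. By \eqref{Pstep},
\begin{equation}\label{cross}
\bPsi^+_{>t}=\bPsi^+_{\ge t}\exp\Big(-\sum_{\Re\omega=t}Q^\omega X(\omega)\Big),\qquad
\bPsi^-_{>t}=\bPsi^-_{\ge t}\exp\Big(\sum_{\Re\omega=t}Q^{-\omega}Y(\omega)\Big).
\end{equation}
On the imaginary $\sigma$-axis $Q$ is positive, and the two ends of the axis are $Q\to\infty$ and $Q\to0$. By \eqref{Wlimit} and \eqref{cross}, there is a $c>0$ such that
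\begin{equation}\label{close}
\begin{aligned}
\bPsi^+_{\ge0},\ \bPsi^-_{>0}&=\mathbf Z\,(1+O(Q^{-c}))&&(Q\to\infty),\\
\bPsi^+_{>0},\ \bPsi^-_{\ge0}&=\mathbf Z\,(1+O(Q^c))&&(Q\to0).
\end{aligned}
\end{equation}
By \eqref{cross} with $t=0$, all four of these functions are bounded at both ends, and so are their inverses. We call the quotients $\bPsi^{-1}\bPsi'$ of any two of them the \emph{Stokes matrices}.

\begin{theorem}\label{dense}
Let $\cH\subset\cG$ be an algebraic subgroup that contains the Stokes matrices for all imaginary $\sigma$ with $|\sigma|$ large. Then $\cH=\cG$.
\end{theorem}

\begin{proof}
Let $\fh$ be the Lie algebra of $\cH$. The hypothesis passes to the image of $\cH$ when we omit factors or lower $d$. We use the fact that a finite sum $\sum_\omega c_\omega Q^\omega$ with distinct imaginary $\omega$ tends to $0$ at one end only if every $c_\omega$ is $0$.

\medskip\noindent\emph{Step 1: removing one factor at a time.} By \eqref{cross} with $t=0$, we have $X(\omega),Y(\omega)\in\fh$ when $\Re\omega=0$. Let $t>0$, and suppose that $X(\omega),Y(\omega)\in\fh$ whenever $|\Re\omega|<t$. We claim that
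\begin{equation}\label{peel}
X(\omega)-Y(-\omega)\in\fh\qquad\text{whenever }|\Re\omega|=t.
\end{equation}
Indeed, \eqref{Wlimit} and \eqref{cross} give
\begin{align*}
(\bPsi^+_{>-t})^{-1}\bPsi^-_{\ge t}&=1+\sum_{\Re\omega=-t}Q^\omega\big(X(\omega)-Y(-\omega)\big)+o(Q^{-t})&&(Q\to\infty),\\
(\bPsi^-_{>-t})^{-1}\bPsi^+_{\ge t}&=1+\sum_{\Re\omega=t}Q^\omega\big(X(\omega)-Y(-\omega)\big)+o(Q^t)&&(Q\to0).
\end{align*}
The left sides differ from Stokes matrices by factors that lie in $\cH$, so they lie in $\cH$. Taking logarithms and reducing modulo $\fh$ gives \eqref{peel}.

\medskip\noindent\emph{Step 2: separating the two terms.} We show that $\fh$ contains every $X(\omega)$ and $Y(\omega)$ in each of the following cases:
\begin{itemize}
\item[(a)] all $s_i\ge3$;
\item[(b)] all $s_i=2$, and the quadruples have the same $\lambda$ and the same $\alpha\ne0$;
\item[(c)] there is one quadruple, and it has $s=2$ and $\alpha=0$.
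\end{itemize}
By induction on $|\Re\omega|$, it suffices to separate the two terms of \eqref{peel}.

In case (a), $\fh$ contains the diagonal elements $[X(\omega'),Y(\omega')]$ with $|\Re\omega'|<t$. It is therefore a sum of joint eigenspaces for their adjoint actions. Each non-zero component of such an element has the form $E_{j'+r,j'+r}-E_{j',j'}$. Since $s\ge3$, this acts on $X_j$ with eigenvalue $2$ if $j'\equiv j$, with eigenvalue $-1$ if $j'\equiv j\pm r\pmod s$, and with eigenvalue $0$ otherwise. On $Y_j$ the signs are reversed. So $-1$ never occurs on a $Y_j$, and $1$ never occurs on an $X_j$.

Suppose that $\Im\omega\le0$, and consider a non-zero component $e(\omega\eps)X_j$ of $X(\omega)$. By Lemma \ref{omega}(ii), $|m_j|>A/2$. So one of $j'=j\pm r$ has $|m_{j'}|<|m_j|$, and its exponent $\omega'$ has $|\Re\omega'|<t$. The corresponding diagonal element acts on our component with eigenvalue $-1$. Thus no non-zero component of $X(\omega)$ has the same joint eigenvalue as a non-zero component of $Y(-\omega)$, and both terms lie in $\fh$. If $\Im\omega>0$, apply the same argument to $Y(-\omega)$.

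In case (b), no exponent is real. If two exponents had sum zero, Lemma \ref{omega}(i) would force $m_{j'}=-m_j$ and then $\Omega(m_j)\in\mathbb R$. So at least one term of \eqref{peel} is $0$.

In case (c), $m_j=\frac14+\frac j2$. The exponents are real, and those of $j$ and $-1-j$ are opposite. Hence $Y(-\omega)=e(-2\beta)X(\omega)$. Admissibility gives $e(2\beta)\ne1$, so both terms are multiples of their difference.

\medskip\noindent\emph{Step 3: one factor.} Here Step 2 always applies. Since $X_{j+s}=X_j$ and $\Omega(m_{j+s})=\Omega(m_j)+1$, the algebra $\fh$ contains $e((\Omega(m_j)+n)\eps/\lambda)X_j$ for all $n\in\Z$. These elements span $\Lambda E_{j+r,j}$. As $r$ is prime to $s$, the spaces $\Lambda E_{j+r,j}$ generate $\fsl_s(\Lambda)$.

\medskip\noindent\emph{Step 4: two factors.} Denote the quadruples by $(A,\alpha,\beta,\lambda)$ and $(A',\alpha',\beta',\lambda')$, and suppose that $\fh$ is proper. By Step 3 and Goursat's lemma, $\fsl_s(\Lambda)$ and $\fsl_{s'}(\Lambda)$ have a common non-zero quotient on which the two projections of $\fh$ agree. This quotient is perfect, so we may take it to be simple. The nilpotent ideals generated by $\eps$ then map to zero. We may thus assume that $d=0$, that $s=s'$, and that $\fh$ is the graph of an automorphism $\iota$ of $\fsl_s(\C)$. In particular, both components of a non-zero element of $\fh$ are non-zero. We show that the two quadruples are equal, which is a contradiction.

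First suppose that $\fh$ contains every $X(\omega)$ and $Y(\omega)$, as it does when $s\ge3$. Then the two factors have the same exponents. Ordering them by real part, we find an integer $c$ such that, for all $j$,
\begin{equation*}
\omega_{1,j}=\omega_{2,j+c},\qquad\iota(X_j)=X'_{j+c},\qquad\iota(Y_j)=Y'_{j+c}.
\end{equation*}
Replacing $j$ by $j+s$ gives $\lambda=\lambda'$. We have $[X_0,X_j]\ne0$ exactly when $j\equiv\pm r\pmod s$. So $r'\equiv\pm r$, and $A=A'$ because both are at most $\frac12$. When $\Omega(m_j)$ is summed over $s$ consecutive values of $j$, the terms involving $\nu$ cancel. This gives $m_j=m'_{j+c}$, so that $c=0$ and $\alpha=\alpha'$.

Now $\iota$ multiplies each $E_{j+r,j}$ by $\xi:=e(\beta'-\beta)$ and each $E_{j,j+r}$ by $\xi^{-1}$. But $E_{j,j+r}$ is an iterated bracket of $s-1$ matrices of the first kind. Hence $\xi^s=1$, and $\beta=\beta'$.

It remains to treat $s=2$. Let $t$ be the least value of $|\Re\omega|$ over the exponents of both factors. By Step 1, \eqref{peel} holds for this $t$. Choose an exponent $\omega$ with $|\Re\omega|=t$.

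If exactly one of $\alpha$ and $\alpha'$ is $0$, then one factor has only real exponents and the other has none. So $X(\omega)-Y(-\omega)$ lies in a single factor. It is non-zero by the discussion of cases (b) and (c), and this is impossible.

If neither is $0$, every exponent with $|\Re\omega|=t$ comes from some $m_j\in(-\frac14,\frac14)$ and has positive imaginary part. So $Y(-\omega)=0$ and $X(\omega)\in\fh$, which means that $\omega$ is an exponent of both factors. By Lemma \ref{omega}(iii), the ratio $\Re\omega/\Im\omega$ determines $m_j$. Hence $\alpha=\alpha'$ and $\lambda=\lambda'$. We are in case (b), and the argument above applies.

If $\alpha=\alpha'=0$, the non-zero elements $X(\pm t)-Y(\mp t)$ show that $\lambda=\lambda'$ and that $\iota$ preserves the lines $\C E_{0,1}$ and $\C E_{1,0}$. So $\iota$ is conjugation by a diagonal matrix. Rescale $\tau$ so that $\lambda=1$. The Stokes matrix $(\bPsi^+_{\ge0})^{-1}\bPsi^-_{>0}$ tends to $1$ as $Q\to\infty$, so it lies in the identity component of $\cH$ for large $Q$. Its two components therefore have the same diagonal. Put $\zeta=e(\beta)$. By \eqref{Wstep} and \eqref{Wlimit}, the first component is diagonally conjugate to
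\begin{equation*}
(1+\zeta Q^{-1/4}E_{0,1})(1+\zeta Q^{-3/4}E_{1,0})\cdots\ \cdots(1-\zeta^{-1}Q^{-3/4}E_{1,0})(1-\zeta^{-1}Q^{-1/4}E_{0,1}).
\end{equation*}
The upper left entry of this product is $1+(\zeta^2-1)Q^{-1}+O(Q^{-2})$. Thus $e(2\beta)=e(2\beta')$, and $\beta=\beta'$.

\medskip\noindent\emph{Step 5: any number of factors.} Fix $i$. For each $i'\ne i$, Step 4 gives elements of $\fh$ with arbitrary $i$-th component and zero $i'$-th component. An iterated bracket of such elements, one for each $i'$, lies in the $i$-th factor. These brackets span that factor because it is perfect. Hence $\fh=\operatorname{Lie}\cG$.
\end{proof}

By Theorem \ref{continuation}, the coordinates of $\mathbf W$ lie in $\cK$.

\begin{theorem}\label{rigid}
Let $\rho$ be a rational representation of $\cG$ on a finite-dimensional complex space $\mathcal E$. Let $\mathcal S$ be a $\cK$-subspace of $\cK\otimes\mathcal E$ spanned by vectors that are meromorphic in the whole $\tau$-plane. Suppose that $\rho(\mathbf W)^{-1}\mathcal S$ is stable under $\sigma\mapsto\sigma+N$ for some $N\in\mathbb N$. Then $\mathcal S=\cK\otimes\mathcal E_0$ for a $\cG$-stable subspace $\mathcal E_0$ of $\mathcal E$.
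\end{theorem}

\begin{proof}
Passing to an exterior power, we may assume that $\mathcal S$ is a line. It is spanned by a vector $v(\tau)$ which is holomorphic and non-zero at $\tau=0$. Put $v_0:=\rho(Z_0)^{-1}v(0)$. We claim that $\rho(\bPsi)^{-1}v$ takes its values in $\C v_0$ for each of the four functions $\bPsi$ in \eqref{close}. The stabilizer of $\C v_0$ then contains the Stokes matrices, so it is $\cG$ by Theorem \ref{dense}. It follows that $v$ itself takes its values in $\C v_0$, which proves the theorem.

Let $w:=\rho(\bPsi^+_{\ge0})^{-1}v$. For large $|\sigma|$ in the closed right half-plane, $w$ is holomorphic and of exponential type, by Theorem \ref{continuation}. It is bounded at both ends of the imaginary axis, and it tends to $v_0$ as $Q\to\infty$.

Replace $N$ by a multiple so that all the factors in \eqref{Wstep} have period $N$. Take coordinates $w_a$ in a basis of weight vectors for the diagonal torus of $\prod_i\SL_{s_i}(\C)$, and fix an index $b$ with $(v_0)_b\ne0$. In this basis, the tuple of matrices $Q^V$ acts diagonally by powers of $Q$. The hypothesis therefore gives, for each $w_a\not\equiv0$,
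\begin{equation*}
\frac{w_a}{w_b}(\sigma+N)=e^{\kappa N}\frac{w_a}{w_b}(\sigma)
\end{equation*}
with a constant $\kappa$, which we choose so that $|\Im\kappa|\le\pi/N$.

For a suitable constant $C$, the function $f:=w_a-Ce^{\kappa\sigma}w_b$ vanishes on a real progression with difference $N$. Also $\log|f(iy)f(-iy)|\le\pi y/N+O(1)$. By Lemma \ref{carleman}, $f=0$. If $\kappa$ were not real, then $w_a$ would decay exponentially at one end of the imaginary axis while remaining bounded at the other. The same lemma rules this out. So $\kappa$ is real, and since $w_a/w_b$ has a limit as $Q\to\infty$, we get $\kappa=0$. Thus the line spanned by $w$ is constant, and it is $\C v_0$. The same argument applies to $\bPsi^+_{>0}$, with the limit taken as $Q\to0$.

Now let $\ell$ be a linear form with $\ell(v_0)=0$, and let $f:=\ell(\rho(\bPsi^-_{>0})^{-1}v)$. For large $|\sigma|$ in the closed left half-plane, $f$ is holomorphic and of exponential type. It is bounded as $Q\to0$. Since $\ell(w)=0$, \eqref{close} shows that $f=O(Q^{-c})$ as $Q\to\infty$. By Lemma \ref{carleman}, $f=0$. The function $\bPsi^-_{\ge0}$ is compared with $\bPsi^+_{>0}$ in the same way. This proves the claim.
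\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
Let $\cO$ be the coordinate ring of $\cG$. It is the polynomial ring in the Taylor coefficients of the entries, modulo the determinant equations and their first $d$ derivatives. Let $\cO_D\subset\cO$ be the image of the polynomials of degree at most $D$. The group acts on $\cO_D$ by $(\rho(h)P)(g)=P(h^{-1}g)$.

Taylor series in $\tau$ and in $\sigma$ are related by the automorphism $\eps\mapsto(\sigma+\eps)^{-1}-\tau$ of $\Lambda$. This acts on $\cO_D$ by an invertible matrix over $\C[\tau,\tau^{-1}]$.

Suppose that the theorem fails for some $d$. Clearing denominators and using Lemma \ref{field}, we obtain a triangular list $p_1,\dots,p_n$ and a relation
\begin{equation}\label{relation}
\sum_{a=1}^np_aP_a(\mathbf U)=0,\qquad P_a\in\cK\otimes\cO,
\end{equation}
in which $\sum_ap_aP_a$ is not the zero function on $\cG$. Delete every $p_a$ which is a $\cK$-linear combination of its predecessors. The list remains triangular, and it is now linearly independent over $\cK$. Shorten it so that $n$ is least for which \eqref{relation} has a non-zero solution $(P_1,\dots,P_n)$. Choose $N$ so that \eqref{triangular} holds, $U$ has period $N$ in $\tau$, and $\widetilde{\mathbf U}:=\mathbf W^{-1}\mathbf U$ has period $N$ in $\sigma$.

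Let $I_D$ be the $\cK$-space of solutions of \eqref{relation} with all $P_a\in\cK\otimes\cO_D$. When written in terms of Taylor series in $\tau$, it is stable under $\tau\mapsto\tau+N$. Its reduced echelon basis is therefore periodic. A periodic element of $\cK$ is meromorphic in the whole plane. Hence $I_D$ is defined over the field of functions meromorphic on $\C$.

Put $\widetilde P_a:=\rho(\mathbf W)^{-1}P_a$, so that \eqref{relation} reads $\sum_ap_a\widetilde P_a(\widetilde{\mathbf U})=0$. Let a star denote the substitution $\sigma\mapsto\sigma+N$ in the coefficients. Making this substitution in the relation and using \eqref{triangular}, we see that $\rho(\mathbf W)^{-1}I_D$ is stable under
\begin{equation}\label{shift}
(\widetilde P_b)_b\longmapsto\Big(\sum_{a\ge b}c_{ab}\widetilde P_a^*\Big)_b.
\end{equation}

Let $J_D$ be the space of last components $P_n$ of elements of $I_D$. Since $c_{nn}\ne0$, Theorem \ref{rigid} applies to $J_D$. So $\bigcup_DJ_D=\cK\otimes J$, where $J\subset\cO$ is stable under left translations. Moreover $J$ is an ideal, and it is non-zero by the minimality of $n$. Hence $J=\cO$, and there is a solution with $P_n=1$. By minimality it is unique, so its coefficients are meromorphic on $\C$.

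As the $p_a$ are linearly independent over $\cK$, some $P_b$ in this solution is not constant on $\cG$. Take the largest such $b$. By uniqueness, \eqref{shift} multiplies the solution by $c_{nn}$. Comparing $b$-th components gives
\begin{equation*}
c_{bb}\widetilde P_b^*\equiv c_{nn}\widetilde P_b\quad\text{modulo }\cK\cdot1.
\end{equation*}
So Theorem \ref{rigid} applies to the line spanned by $P_b$ in $\cK\otimes(\cO_D/\C)$. It gives a non-constant $P\in\cO$ for which $\C+\C P$ is $\cG$-stable. The action on this plane is triangular. It is then trivial, because $\cG$ is connected and has perfect Lie algebra. So $P$ is invariant under left translations, and hence constant. This contradiction completes the proof.
\end{proof}

\section{Proofs of the corollaries}\label{pc}

\begin{proof}[Proof of Corollary \textup{\ref{complete}}]
We eliminate series from a given identity. For $z\in\Q+\Q\tau$, the functions $\vartheta_j(z)$ are modular forms times powers of $q$, so they lie in $\cM$. Thus \eqref{theta} removes the series with $A>1$. Euler's evaluation removes those with $A=1$.

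Identity \eqref{orth} says that
\begin{equation}\label{inverse}
U_A(z)^{-1}=\frac1s\left(e\Big(-\frac{\bar rjl}s\Big)F_A^*\Big(z+\frac{j+l\tau}s\Big)\right)_{j,l},
\end{equation}
where $r-s\le l<r$ and the columns are placed according to $l$ modulo $s$. With \eqref{det}, this writes each series with $\frac12<A<1$ as a constant times a cofactor of a matrix $U_{1-A}$. For $A\le\frac12$, \eqref{rows} and periodicity in $z$ reduce us to the entries of matrices with $0\le\alpha,\beta<1/s$. The entries of $U_{1/2}(0;\lambda\tau)$ are removed by their evaluations.

What remains is a relation among admissible matrices. By Theorem \ref{main}, it follows from \eqref{det}.
\end{proof}

We record two facts for the next proofs. First, let $0<A<1$ and $\alpha,\beta\in\Q$, and exclude the case $A=\frac12$, $2\alpha,2\beta\in\Z$. By \eqref{rows} and \eqref{inverse}, the matrix $U_A(\alpha+\beta\lambda\tau;\lambda\tau)$ is obtained from an admissible matrix, or from its inverse transpose, by multiplying on both sides by invertible matrices over $\cM$. So its entries satisfy no relation over $\cM$ other than \eqref{det}.

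Second, suppose that some rational functions of the entries of the $U_i$ are algebraically independent over $\cM$. Then they remain so together with all their derivatives. To see this, extend them to a transcendence basis, which has $\sum_i(s_i^2-1)$ elements. The entries and their first $d$ derivatives are algebraic over the field generated by this basis and its first $d$ derivatives. The assertion now follows from the transcendence degree in Theorem \ref{main}.

We also note that the $\vartheta_j(z)$ do not all vanish. They are the finite Fourier transform of the $s$ series $\sum_{n\equiv c\,(\mathrm{mod}\,s)}q^{n^2/(2rs)}e(-nz/r)$, and by the Jacobi triple product identity at most one of these is zero.

\begin{proof}[Proof of Corollary \textup{\ref{single}}]
The three listed families lie in $\cM$ by Euler's evaluation, \eqref{rr}, \eqref{rogers}, \eqref{rec} and \eqref{theta}. Any other series with $A<1$ is an entry of a matrix covered by the first fact. By \eqref{theta}, any other series with $A>1$ is a non-zero linear form over $\cM$ in the entries of such a matrix $U_{1-1/A}$. In both cases the series is transcendental over $\cM$, and the second fact applies.
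\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{only}}]
Let $A=1/s$, $x=e(z)$ and $U=U_A(z)$. Then $f_k$ is the entry of $U$ in row $k'$ and column $0$. Also $g_k=x^{-k}q^{k^2/(2s)}F_s(k\tau-sz)$. Applying \eqref{theta} at $z-k\tau/s$, and then \eqref{inverse}, we get
\begin{equation*}
(q)_\infty g_k=\frac1s\sum_{j=0}^{s-1}\vartheta_j(z)e\Big(\frac{jk}s\Big)F_A^*\Big(z+\frac{j-k\tau}s\Big)=(\vartheta U^{-1})_{k'},
\end{equation*}
where $\vartheta$ is the non-zero row $(\vartheta_0(z),\dots,\vartheta_{s-1}(z))$. The product of $\vartheta U^{-1}$ with column $0$ of $U$ is $\vartheta_0(z)$, and this is \eqref{dissection}.

For $s\ge3$, the group $\SL_s$ acts transitively on the pairs consisting of a non-zero row and a non-zero column with a given product. By the first fact, the point with coordinates $g_k,f_k$ is thus generic over $\cM$ on the irreducible quadric \eqref{dissection}. This proves the first assertion. In particular, $f_0$ and $g_0$ are algebraically independent. For $x=1$, distinct pairs $(s,\lambda)$ give distinct admissible quadruples $(1/s,0,0,\lambda)$. Theorem \ref{main} and the second fact now give the remaining assertion.
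\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{free}}]
Theorem \ref{four} holds for all $z$. So we can eliminate series as in the proof of Corollary \ref{complete}, leaving a polynomial in the entries of matrices $U_A(cw+\alpha+\beta\lambda\tau;\lambda\tau)$. Here $A\le\frac12$, $0\le\alpha,\beta<1/s$, $c\ne0$, and the tuples $(A,c,\alpha,\beta,\lambda)$ are distinct. Expand this polynomial in a fixed basis of the polynomial ring modulo the relations \eqref{det}.

For rational $w$ outside a closed discrete subset of $\mathbb R$, reducing $cw+\alpha$ modulo $1/s$ gives distinct admissible quadruples. This reduction only permutes columns and multiplies rows by roots of unity. By Theorem \ref{main}, all the coefficients of the expansion vanish at these $w$. Being holomorphic, they vanish identically.
\end{proof}

\section{Concluding remarks}\label{cr}

The proof shows why the Rogers-Ramanujan functions are exceptional. Each Stokes matrix compares two infinite products of elementary matrices, one for each side of $\tau=0$. For $(A,\alpha,\beta)=(\frac12,0,0)$ the two products agree factor by factor, so the Stokes matrices are trivial. This is the vanishing of $1-e(-2\beta)$ in case (c) of Step 2. The least positive exponent is then $\Omega(\frac14)=\frac15$, the power of $q$ in the Rogers-Ramanujan continued fraction $q^{1/5}H(q)/G(q)$. For every admissible quadruple, the Stokes matrices generate a Zariski dense subgroup of $\SL_s$, so no intermediate behaviour occurs.

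We close with three problems that our results leave open.

\medskip\noindent
(1) The full theorem of Dixit and Kumar has $(bq)_m$ in place of $(q)_m$ in $g_k$. For $b\ne1$ these series satisfy inhomogeneous recurrences, and they include mock theta functions. What are the relations among them? One expects extensions of $\SL_s$ by vector groups to appear.

\medskip\noindent
(2) We have allowed all bases $q^\lambda$, but not the bases $\zeta q^\lambda$ with $\zeta$ a root of unity. Does Theorem \ref{main} extend to them? This seems to require the Stokes matrices at other roots of unity.

\medskip\noindent
(3) Section \ref{pmr} deduces algebraic independence from the Zariski density of the Stokes matrices. Which groups do the Stokes matrices generate for Nahm sums of higher rank, and for the $q$-series attached to hyperbolic knots in \cite{gz}?

\begin{thebibliography}{99}

\bibitem{ak} J.~E. Andersen and R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. \textbf{330} (2014), 887--934.

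\bibitem{yesto} G.~E. Andrews, \emph{Partitions: Yesterday and Today}, New Zealand Mathematical Society, Wellington, 1979.

\bibitem{aar2} G.~E. Andrews and B.~C. Berndt, \emph{Ramanujan's Lost Notebook, Part II}, Springer, New York, 2009.

\bibitem{cgz} F. Calegari, S. Garoufalidis and D. Zagier, \emph{Bloch groups, algebraic $K$-theory, units, and Nahm's conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023), 383--426.

\bibitem{dk} A. Dixit and G. Kumar, \emph{The Rogers-Ramanujan dissection of a theta function}, arXiv:2411.06412.

\bibitem{fw} V. Fantini and C. Wheeler, \emph{Summability for state integrals of hyperbolic knots}, arXiv:2410.20973.

\bibitem{ggm} S. Garoufalidis, J. Gu and M. Mari\~no, \emph{The resurgent structure of quantum knot invariants}, Comm. Math. Phys. \textbf{386} (2021), 469--493.

\bibitem{gk} S. Garoufalidis and R. Kashaev, \emph{From state integrals to $q$-series}, Math. Res. Lett. \textbf{24} (2017), 781--801.

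\bibitem{gw} S. Garoufalidis and C. Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.

\bibitem{gz} S. Garoufalidis and D. Zagier, \emph{Knots and their related $q$-series}, SIGMA \textbf{19} (2023), Paper 082.

\bibitem{hb} C. Hakimoglu-Brown, \emph{A complete classification of modular Nahm sums of rank two}, arXiv:2611.12868.

\bibitem{katz} N.~M. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{mcintosh} R.~J. McIntosh, \emph{Some asymptotic formulae for $q$-hypergeometric series}, J. London Math. Soc. (2) \textbf{51} (1995), 120--136.

\bibitem{morita} T. Morita, \emph{A connection formula between the Ramanujan function and the $q$-Airy function}, arXiv:1104.0755.

\bibitem{pattern} \emph{Pattern-avoiding permutations and differential transcendence}, preprint, arXiv:2612.26140.

\bibitem{vdps} M. van der Put and M.~F. Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, Berlin, 2003.

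\bibitem{rogers} L.~J. Rogers, \emph{Second memoir on the expansion of certain infinite products}, Proc. London Math. Soc. \textbf{25} (1894), 318--343.

\bibitem{roques} J. Roques, \emph{Generalized basic hypergeometric equations}, Invent. Math. \textbf{184} (2011), 499--528.

\bibitem{titchmarsh} E.~C. Titchmarsh, \emph{The Theory of Functions}, 2nd ed., Oxford University Press, 1939.

\bibitem{zagier} D. Zagier, \emph{The dilogarithm function}, in: Frontiers in Number Theory, Physics, and Geometry II, Springer, Berlin, 2007, 3--65.

\bibitem{mock} D. Zagier, \emph{Ramanujan's mock theta functions and their applications (after Zwegers and Ono-Bringmann)}, Ast\'erisque \textbf{326} (2009), 143--164.

\end{thebibliography}

\end{document}
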